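\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\g}{\mathsf{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Sing}{{\rm Sing}}
\newcommand{\dfn}[1]{\medskip\noindent{\sc #1:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Phase transitions on rank 1 manifolds]{Phase transitions of geodesic\\ flows on rank 1 manifolds}
\author{Claude}
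\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed rank 1 surface, the multiple $q\psi^u$ of the geometric potential has a unique equilibrium state for all $q<1$, by a theorem of Burns, Climenhaga, Fisher and Thompson. We prove that this fails in every dimension at least three, and that $q=0$ is the only parameter for which uniqueness holds on all closed rank 1 manifolds. Moreover, the pressure of $q\psi^u$ can have first order phase transitions at any prescribed countable subset of a compact interval in $(0,1)$, for instance at a dense one.
\end{abstract}

\maketitle

\section{Introduction}

The geometric potential $\psi^u$ links the thermodynamic formalism of a flow to its smooth structure. Since the work of Bowen and Ruelle \cite{BR}, the family $q\psi^u$ has been used to interpolate between the measure of maximal entropy ($q=0$) and the smooth measure ($q=1$), and its pressure $P(q\psi^u)$ to describe Lyapunov spectra, see e.g.\ \cite{BG}. For geodesic flows in negative curvature, this pressure is analytic in $q$ and equilibrium states are unique.

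For rank 1 manifolds of nonpositive curvature, Knieper proved uniqueness at $q=0$ \cite{Knieper}. Burns, Climenhaga, Fisher and Thompson proved it under the {\em pressure gap} $P(\Sing,q\psi^u)<P(q\psi^u)$, where $\Sing$ is the singular set. They verified the gap for all $q<1$ on surfaces, and in general for $q$ in a neighborhood of $0$ that depends on the manifold \cite[Theorems A, C, D]{BCFT}. The transition at $q=1$ on surfaces is described in \cite{BBFS}. Lima and Poletti showed that the unit tangent bundle is a single homoclinic class, and deduced uniqueness from the gap by symbolic dynamics \cite{LP}; see \cite{LOP} for more general surfaces. These works leave open whether the theorem for surfaces, \cite[Theorem C]{BCFT} and \cite[Theorem 1.3]{LP}, holds in higher dimension.

We show that it does not. Our main result says that phase transitions can be placed at will. All manifolds and metrics are $C^\infty$.

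\begin{maintheorem}
Let $0<q_0<q_1<1$, and let $D\subset(q_0,q_1)$ be any countable set. There is a closed rank $1$ manifold whose geodesic flow has the following properties:
\begin{enumerate}[$(1)$]
\item The points of $(q_0,q_1)$ where $q\mapsto P(q\psi^u)$ is not differentiable are exactly the points of $D$.
\item For all $q\in[q_0,q_1]$, every equilibrium state of $q\psi^u$ is supported on $\Sing$. In particular, $P(\Sing,q\psi^u)=P(q\psi^u)$.
\item For all $q\in[q_0,q_1]$, there are uncountably many ergodic equilibrium states.
\end{enumerate}
\end{maintheorem}

The definitions are in Section \ref{ss-npc}. A convex function is differentiable off a countable set, so nothing more than (1) can be asked of $D$. The dimension of the manifold depends on $q_0,q_1$, but the failure of uniqueness starts in dimension three.

\begin{theorem}\label{thm-low}
Let $n\geq3$ and $\min\{\frac13,\frac1{n-2}\}<q_0<1$. There are a closed rank $1$ manifold of dimension $n$ and $h_0>0$ such that, for all $q\in[q_0,1)$, we have $P(q\psi^u)=(1-q)h_0$ and the ergodic equilibrium states of $q\psi^u$ are the Liouville measures of a continuum of parallel totally geodesic submanifolds.
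\end{theorem}

The gap can fail even if there are no flat strips.

\begin{theorem}\label{thm-quartic}
Let $n\geq3$ and $\frac15<q_0<1$. There is a closed rank $1$ manifold of dimension $n$, negatively curved outside a closed totally geodesic hyperbolic hypersurface $\Sigma$, such that for all $q\in[q_0,1)$ the only equilibrium state of $q\psi^u$ is the Liouville measure of $T^1\Sigma=\Sing$.
\end{theorem}

Negative parameters require a different mechanism.

\begin{theorem}\label{thm-negative}
Let $n\geq5$ and $q_0<0$. There is a closed rank $1$ manifold of dimension $n$ such that, for all $q\leq q_0$, the potential $q\psi^u$ has exactly two ergodic equilibrium states. They are carried by the two orientations of a singular closed geodesic.
\end{theorem}

For $q\geq1$, both orientations of a closed geodesic of zero curvature on a rank 1 surface are equilibrium states, by the Ruelle inequality. Together with Theorems \ref{thm-low} and \ref{thm-negative}, this singles out Knieper's theorem.

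\begin{theorem}
The potential $q\psi^u$ has a unique equilibrium state on every closed rank $1$ manifold if and only if $q=0$.
\end{theorem}

All examples are obtained by inserting a very small copy of a suitable {\em core} into a hyperbolic manifold. An orbit that spends time $T$ in the core expands each flat direction by a factor of order at least $T$. For $q>0$ this polynomial factor makes a renewal series converge, and shrinking the core makes the series small. Phase transitions caused by a convergent renewal series go back to Hofbauer \cite{Hofbauer}, and Dal'bo, Otal and Peign\'e used a similar effect in cusps \cite{DOP}. For $q<0$ the polynomial factor has the wrong sign. We then rotate the core so that orbits rarely aim at the most expanding closed geodesic, by a parameter selection in the spirit of \cite{Jakobson}.

Warped necks around flat submanifolds were studied in \cite{LMM} and, in connection with the pressure gap, in \cite{CKP}. Prescribed phase transitions were obtained by Kucherenko, Quas and Wolf for specially designed continuous potentials on full shifts \cite{KQW,KQ}. Here the potential is imposed by the metric. We do not know whether Theorem \ref{thm-negative} holds in dimensions three and four.

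\section{Preliminaries}

We write $c,C$ for positive constants, which may change from line to line. Geodesics have unit speed.

\subsection{Geodesic flows in nonpositive curvature}\label{ss-npc}

Let $M$ be a closed $n$--manifold of nonpositive curvature, with geodesic flow $\vf$. The set $\Sing\subset T^1M$ consists of the vectors whose geodesic has a nonzero parallel perpendicular Jacobi field, and $M$ has {\em rank $1$} if $\Sing\neq T^1M$. See \cite{Eberlein,BCFT} for background.

Along a geodesic $\gamma$, let $K(t)\geq0$ be the matrix of $w\mapsto-R(w,\dot\gamma)\dot\gamma$ in a parallel orthonormal frame of $\dot\gamma^\perp$. We consider symmetric solutions of the Riccati equation
$$U'+U^2=K.$$
They obey the comparison principle \cite{EH}: if $V'+V^2\leq K$ and $V(t_0)\leq U(t_0)$, then $V\leq U$ for $t\geq t_0$. Thus nonnegative solutions stay nonnegative and bounded, and $U(0)=I$ implies $U(t)\geq(1+t)^{-1}I$. We will also use a scalar stability property. Let $v\geq0$ and $\bar v\geq c$ be bounded functions on an interval of length $L$. Since $w=v-\bar v$ solves a linear equation with damping $v+\bar v\geq c$,
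\begin{equation}\label{eq-stab}
v'+v^2=\bar v'+\bar v^2+O(1/L)\quad\Longrightarrow\quad\int|v-\bar v|\,dt=O(1).
\end{equation}

\dfn{The geometric potential} The unstable bundle $E^u$ is the graph of a continuous field $U^u\geq0$ of solutions of the Riccati equation, and $\psi^u=-\frac{d}{dt}\big|_{t=0}\log\det(d\vf^t|_{E^u})$. It is cohomologous to $-\tr U^u$. Writing $\chi(\mu)=\int\tr U^ud\mu$, we have
$$P(q\psi^u)=\sup\{h(\mu)-q\chi(\mu):\mu\text{ is an invariant probability}\}.$$
The maximizers are the {\em equilibrium states}. Restricting to measures on $\Sing$ defines $P(\Sing,q\psi^u)$.

\dfn{Jacobian of a segment} For a geodesic $\gamma:[0,T]\to M$, let $U$ be the solution with $U(0)=I$, and put $J(\gamma)=\exp\int_0^T\tr U\,dt$.

\medskip
If $\mathsf C,\mathsf S$ are the Jacobi tensors with initial data $(I,0)$ and $(0,I)$, then $J(\gamma)=\det(\mathsf C+\mathsf S)(T)$. Since $\mathsf C^{-1}\mathsf S\geq0$, comparison gives
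\begin{equation}\label{eq-J}
\ve I\leq U^u(\dot\gamma(0))\leq\ve^{-1}I\quad\Longrightarrow\quad\Big|\int_0^T\tr U^udt-\log J(\gamma)\Big|\leq n|\log\ve|.
\end{equation}

\dfn{Warped products \cite{BO}} Let $\Sigma$ be a closed hyperbolic $m$--manifold (a circle if $m=1$), let $B$ be a hyperbolic space or a line, and let $\rho$ be the distance to a point $o\in B$. If $f:B\to[1,\infty)$ is convex and $f(o)=1$, then $\g_B+f^2\g_\Sigma$ has nonpositive curvature. Along a geodesic $(y(t),x(t))$, the curve $x$ is a reparametrized geodesic of $\Sigma$, and
\begin{equation}\label{eq-warp}
\kappa:=f^2|\dot x|\text{ is constant},\qquad\nabla_t\dot y=\kappa^2f^{-3}\nabla f.
\end{equation}
Hence $\rho$ is convex and $(\cosh\rho)''\geq|\dot y|^2$. If a complete geodesic has bounded $\rho$, then $y$ is constant, $f(y)=1$ and $K=\diag(I_{m-1},\Hess_yf)$.

We also use metrics of the form
\begin{equation}\label{eq-double}
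d\rho^2+F(\rho)^2\g_\Sigma+G(\rho)^2\g_{S^{n-m-1}}.
\end{equation}
The eigenvalues of the curvature operator are among $-F''/F$, $-G''/G$, $-F'G'/FG$, $-(1+F'^2)/F^2$ and $(1-G'^2)/G^2$. The curvature is therefore negative if
\begin{equation}\label{eq-neg}
F',F'',G''>0\quad\text{and}\quad G'>1.
\end{equation}
When $n-m=1$, the sphere consists of two points and $G$ is to be ignored.

\subsection{Addresses and entropy}

Fix a bounded Borel fundamental domain $\cF$ for $\Gamma=\pi_1(M)$ in the universal cover.

\dfn{Address of a path} It is the element $g\in\Gamma$ such that the lift starting in $\cF$ ends in $g\cF$. Addresses multiply under concatenation.

\begin{lemma}\label{lem-entropy}
Let $\Omega:\Gamma\to[0,\infty)$ be summable and let $\mu$ be ergodic. For $\mu$--a.e.\ $v$ and all $t_0\geq0$, the address $g_t$ of the geodesic of $v$ restricted to $[t_0,t]$ satisfies
$$\limsup_{t\to\infty}\tfrac1t\log\Omega(g_t)\leq-h(\mu).$$
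\end{lemma}

\begin{proof}
As $\Omega$ has countably many translates, we may take $t_0=0$. We may also assume $h(\mu)>0$. Let $0<h_1<h_2<h(\mu)$. By the Brin--Katok formula \cite{BK}, a.e.\ vector belongs to one of countably many sets $E$ on which, for some $\ve>0$ and uniformly for large $N$, the $(N,2\ve)$--Bowen balls have measure at most $e^{-h_2N}$. Only $O(e^{h_1N})$ elements $g$ satisfy $\Omega(g)\geq e^{-h_1N}$. By convexity of the distance, the vectors with $g_t=g$ for some $t\in[N-1,N]$ are covered by $O_\ve(1)$ Bowen balls of size $(N,\ve)$. So the vectors of $E$ with $\Omega(g_t)\geq e^{-h_1N}$ for some such $t$ have measure $O(e^{(h_1-h_2)N})$. Apply the Borel--Cantelli lemma.
\end{proof}

\subsection{Hyperbolic manifolds with wide tubes}

The {\em hyperbolic tube} of radius $\rho_0$ around $\Sigma$ is given by \eqref{eq-double} with $F=\cosh$, $G=\sinh$ and $\rho\leq\rho_0$. The next lemma is a standard separability argument, cf.\ \cite{Long}.

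\begin{lemma}\label{lem-tube}
For $1\leq m<n$ there is a closed hyperbolic $m$--manifold $\Sigma$ whose hyperbolic tube of any given radius embeds isometrically in some closed hyperbolic $n$--manifold.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be a torsion-free subgroup of finite index in the group of isometries of $\HH^n$ defined over $\Z[\sqrt2]$, for the form $-\sqrt2x_0^2+x_1^2+\cdots+x_n^2$. Let $H\subset\Gamma_0$ be the subgroup fixing the basis vectors $e_i$ with $i>m$. Both $\Gamma_0\backslash\HH^n$ and $\Sigma=H\backslash\HH^m$ are compact \cite{BHC}. The subgroups $\Gamma_j=\{g:ge_i\equiv e_i\bmod j\text{ for }i>m\}$ have finite index and contain $H$, and each $g\notin H$ lies in finitely many of them. The elements with $d(g\HH^m,\HH^m)\leq2\rho_0$ form finitely many double cosets of $H$. So the tube of radius $\rho_0$ embeds in $\Gamma_j\backslash\HH^n$ for large $j$.
\end{proof}

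\subsection{Symbolic dynamics}

We need a bound for partition sums whose potential varies slowly in time.

\begin{lemma}\label{lem-slow}
Let $\Sigma$ be a closed hyperbolic surface. Let $\phi_z:T^1\Sigma\to\R$ have zero pressure and depend smoothly, in a H\"older norm, on a parameter $z$ in a compact rectangle. Given $V>0$, there is $C$ such that for all $L\geq1$ and all $(V/L)$--Lipschitz paths $z(t)$,
$$\sum_{g\in\pi_1(\Sigma)}\sup_x\ \exp\int_0^L\phi_{z(t)}(\dot x(t))\,dt\leq CL,$$
where $x$ ranges over the geodesics of length $L$ with address $g$, and $\sup\emptyset=0$.
\end{lemma}

\begin{proof}
Code the flow by a suspension over an irreducible subshift of finite type, with shift $\sigma$ and H\"older roof function \cite{Bowen}. The integral $\Phi_z$ of $\phi_z$ along a fiber has zero pressure. By Sinai's lemma, the Ruelle--Perron--Frobenius theorem and perturbation theory \cite[Chapters 1, 2, 4]{PP}, we have $\Phi_z=\Psi_z+b_z-b_z\circ\sigma$, where $\Psi_z,b_z$ are Lipschitz in $z$ for a H\"older norm, $\Psi_z$ is a function on the one-sided shift, and $\sum_{\sigma\omega'=\omega}e^{\Psi_z(\omega')}=1$.

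A geodesic of length $L$ follows a word $\omega_0\cdots\omega_l$ with $l\leq CL$, and each word is compatible with $O(1)$ addresses. Extend the word to a one-sided sequence $\omega'$ by a tail depending only on $\omega_l$. By bounded distortion, the time at which $\omega_i$ is read is within $O(1)$ of a number $t_i\in[0,L]$ that depends only on $L$ and $\omega_{i+1}\cdots\omega_l$. Put $z_i=z(t_i)$. Replacing $z(t)$ by $z_i$ on the $i$--th fiber costs $O(1/L)$, and $|b_{z_{i+1}}-b_{z_i}|=O(1/L)$. Thus
$$\int_0^L\phi_{z(t)}(\dot x(t))\,dt=\sum_{i<l}\Psi_{z_i}(\sigma^i\omega')+O(1).$$
Sum $\exp\sum_{i<l}\Psi_{z_i}(\sigma^i\omega')$ over $\omega_0$, then over $\omega_1$, and so on up to $\omega_{l-1}$. As $z_i$ does not depend on $\omega_0,\ldots,\omega_i$, the result is $1$. There are $O(L)$ choices of $l$ and $\omega_l$.
\end{proof}

\section{Proof of Main Theorem}

From now on $\Sigma$ is given by Lemma \ref{lem-tube}, and $H=\pi_1(\Sigma)$.

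\subsection{Inserting a core}\label{ss-insert}

We start with the construction common to all theorems.

\dfn{Core} It is the product $\cC$ of $\Sigma$ with a closed ball $\{\rho\leq R\}$ of dimension $n-m$, with a metric of nonpositive curvature that satisfies \eqref{eq-double} and \eqref{eq-neg} near $\partial\cC$. Its {\em trapped set} $\Lambda$ consists of the vectors whose geodesic stays in $\cC$ for all times.

\dfn{Passage} It is a geodesic $\gamma:[0,T]\to\cC$, $T\geq0$, with both endpoints on $\partial\cC$. Its address in $H$ is that of its projection to $\Sigma$.

\medskip
Let $p(q)$ be the supremum of $h(\mu)-q\chi(\mu)$ over the measures on $\Lambda$, and for $g\in H$ let
$$W_q(g)=\sup\{J(\gamma)^{-q}e^{-p(q)T}:\gamma\text{ is a passage with address }g\}.$$

Extend $F,G$ to $[R,\infty)$ keeping \eqref{eq-neg}, with $F'',G''=O(\rho^{-2})$. Then $F',G'$ increase to finite limits $A,A'$. On $\{\rho\geq R\}$ the functions $F,G$ are comparable to $\rho$, the curvature is $O(\rho^{-2})$, and $\Hess\rho^2\geq2c$. So a geodesic segment in this region, on which $\rho$ attains its minimum $\rho_*$ at time $t_*$, satisfies
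\begin{equation}\label{eq-cone}
\rho^2\geq\rho_*^2+c(t-t_*)^2,\qquad\int|\dot x|\,dt\leq\int\frac{F(\rho_*)}{F(\rho)^2}\,dt\leq C,\qquad\int\tr K\,dt\leq C.
\end{equation}

Multiply all lengths by a small $\delta>0$. The warping functions become $F_\delta(\rho)=\delta F(\rho/\delta)$ and $G_\delta(\rho)=\delta G(\rho/\delta)$. As $\delta\to0$, we have $F_\delta(1),F_\delta'(1)\to A$ and $G_\delta(1),G_\delta'(1)\to A'$. Fix $\rho_0$ so large that
$$A<\tfrac12(\cosh\rho_0-A)<\sinh\rho_0,\qquad A'<\tfrac12(\sinh\rho_0-A')<\cosh\rho_0.$$
For small $\delta$ we can then modify $F_\delta,G_\delta$ on $(1,\infty)$ so that they equal $\cosh(\rho-3+\rho_0)$ and $\sinh(\rho-3+\rho_0)$ for $\rho\geq3$, with second derivatives on $[1,3]$ that are positive and bounded independently of $\delta$. Fix a closed hyperbolic manifold $M_0$ containing a tube of radius larger than $\rho_0$, and replace the tube of radius $\rho_0$ by $\{\rho\leq3\}$. We get a closed rank 1 manifold $M_\delta$, negatively curved outside the core. In particular, $\Sing\subset\Lambda$.

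Identify $M_\delta$ with $M_0$ by the radial map $\rho\mapsto\rho_0\rho/3$. Outside $\{\rho\leq1\}$, this identification is bi-Lipschitz uniformly in $\delta$. Choose the fundamental domain of $\Gamma=\pi_1(M_0)$ so that paths in the tube have the same address in $H$ and in $\Gamma$. Since $\rho$ is convex outside the core, two visits of a geodesic to $\{\rho\leq1\}$, or to the core, are separated by time at least $4$.

Let $\cO\subset T^1M_\delta$ be the set of vectors based outside the core. The {\em weight} of a geodesic segment of $M_\delta$ is
$$\exp\int\big(1_{\cO}-q\tr U^u-p(q)/\delta\big)\,dt.$$
In the units of $\cC$, the curvature is bounded everywhere and uniformly negative near $\partial\cC$. So \eqref{eq-J} applies to passages with $\ve$ independent of $\delta$. Hence there is $C_1\geq1$ such that, for $|q|\leq1$, a passage has weight at most $C_1J(\gamma)^{-q}e^{-p(q)T}$. Here and below, passages are measured in the units of $\cC$.

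\dfn{Link} It is a geodesic segment of $M_\delta$ of length at least $1$ that avoids the interior of the core. For $g\in\Gamma$, let $w_q(g)$ be $C_1$ times the supremum of the weights of links with address $g$.

\begin{lemma}\label{lem-link}
As $\delta\to0$, we have $\sum_gw_q(g)\to0$, uniformly for $|q|\leq1$ with $p(q)\geq c>0$.
\end{lemma}

\begin{proof}
Cut a link into pieces with lengths in $[1,2)$. By \eqref{eq-cone}, each piece is homotopic relative to its endpoints to a path of bounded length in $M_0$. So its address lies in a finite set $S$ independent of $\delta$. On a piece we have $\tr U^u\leq C/\delta$ and, by \eqref{eq-cone}, $\int\tr K\leq C/\delta$. The Riccati equation gives $\int\tr (U^u)^2\leq C/\delta$, hence $\int\tr U^u\leq C\delta^{-1/2}$. The weight of the piece is thus at most $\ve_\delta=\exp(2+C\delta^{-1/2}-c/\delta)$, and $\sum_gw_q(g)\leq C_1\sum_{l\geq1}(|S|\ve_\delta)^l\to0$.
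\end{proof}

\begin{proposition}\label{prop-insert}
Let $\mathcal I\subset(0,1)$ be such that $\inf_{\mathcal I}p>0$ and $\sup_{q\in\mathcal I}\sum_gW_q(g)<\infty$. If $\delta$ is small then, for all $q\in\mathcal I$ and all ergodic $\mu$ on $T^1M_\delta$,
\begin{equation}\label{eq-main}
h(\mu)-q\chi(\mu)\leq p(q)/\delta-\mu(\cO).
\end{equation}
In particular $P(q\psi^u)=p(q)/\delta$, and the equilibrium states of $q\psi^u$ are those of its restriction to $\Lambda$.
\end{proposition}

\begin{proof}
If $\mu(\cO)=0$ then $\mu$ is supported on $\Lambda$, and \eqref{eq-main} follows by scaling. Assume $\mu(\cO)>0$. By Lemma \ref{lem-link}, the sum of convolutions $\Omega=\sum_{l\geq0}w_q*(W_q*w_q)^{*l}$ is summable for small $\delta$. For a typical geodesic there are $t_0$ and arbitrarily large $t$ such that $[t_0,t]$ is an alternating concatenation of links and passages that starts and ends with a link. Its weight is at most $\Omega(g_t)$. By the Birkhoff theorem, the weight has exponential rate $\mu(\cO)-q\chi(\mu)-p(q)/\delta$. Apply Lemma \ref{lem-entropy}.
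\end{proof}

\subsection{Cores with variable normal curvature}\label{ss-cores}

Let $m\in\{1,2\}$, $k\geq1$ and $0<\lambda<1$. Write the metric of $B=\HH^{k+1}$ as $dr^2+\cosh^2r\,\g_{\HH^k}$, with coordinates $y=(r,s)$ and origin $o\in\{r=0\}$. Put $\tau=\cosh d(s,o)$, so that $\cosh\rho=\tau\cosh r$. Let $f_1=\cosh\lambda r$, $f_2=\frac18\cosh\rho$ and
$$f=\tfrac12(f_1+f_2)+\vartheta(f_1-f_2),$$
where $\vartheta$ is smooth and convex, with $\vartheta(t)=|t|/2$ for $|t|\geq\frac14$. Then $f$ is convex and $f\geq f_1\geq 1$. It equals $f_1$ on $\{\rho\leq2\}$, and $f_2$ near $\{\rho=R\}$ if $R$ is large. Where $f=1$ we have $r=0$ and $\Hess f=\lambda^2dr^2$.

Let $a_\tau(x)$ be a smooth function of $(\tau,x)\in\R\times\Sigma$, equal to $\lambda^2$ for $\tau\geq\frac54$. Let $\zeta$ be an even cutoff function supported in $[-\frac12,\frac12]$ and equal to $1$ near $0$. On $\cC=\{\rho\leq R\}\times\Sigma$ define
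\begin{equation}\label{eq-metric}
\g=\g_B+\big[f^2+\zeta(r)r^2(a_\tau(x)-\lambda^2)\big]\g_\Sigma.
\end{equation}
This differs from the warped product only in $\{\rho<1\}$. We assume that the $C^2$ norm $\ve_0$ of $a-\lambda^2$ is small, depending on $k,\lambda,\Sigma$. Then the bracket is at least $1$, so the projection to $\Sigma$ does not increase lengths. Since $\max(\rho,1)$ is convex, a geodesic meets $\{\rho\leq1\}$ in a possibly empty interval $[T_1,T_2]$, its {\em inner interval}.

\begin{lemma}\label{lem-core}
If $\ve_0$ is small, then \eqref{eq-metric} is a core, and the following hold.
\begin{enumerate}[$(1)$]
\item $\Lambda$ is the union of the sets $T^1(\{y\}\times\Sigma)$ with $f(y)=1$. On them, $K=\diag(I_{m-1},a_\tau(x),0_k)$.
\item For all $\eta>0$ there is $C_\eta$ such that, if a passage stays in $\{\rho\geq1\}$ during an interval $E$, then $\big|\int_E\tr U-(m-1+\lambda)|E|\big|\leq\eta|E|+C_\eta$.
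\item On the inner interval, $r^2\leq e^{-\lambda(t-T_1)}+e^{-\lambda(T_2-t)}$.
\item Let $N$ be large and $\ell=\frac{20}\lambda\log N$, and assume $3\ell\leq T_2-T_1\leq N$. Let $[n_1,n_2]$ be the largest subinterval of $[T_1+\ell,T_2-\ell]$ with integer endpoints, and let $L=n_2-n_1$. On $[n_1,n_2]$:
\begin{enumerate}[{\rm(a)}]
\item $|\dot y|=O(1/L)$, and $\tau(t)=\bar\tau(t)+O(1/L)$, where $\bar\tau$ belongs to a family of $O(L^3)$ smooth $O(1/L)$--Lipschitz functions depending only on $n_1,n_2$.
\item In the universal cover of $\Sigma$, $d(x(t),\bar x(t))=O(1/L)$ for a geodesic $\bar x$.
\item In a suitable parallel frame,
$$K(t)=\diag(I_{m-1},a_{\tau(t)}(x(t)),0_k)+K_1(t)+O(N^{-9}),$$
where $K_1=O(L^{-2})$ is block diagonal with nonnegative last block.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
On $\{\rho\leq2\}$ write $\g=dr^2+\g_r$. Split a bivector as $\omega=\omega'+\omega''$, where $\omega'$ is divisible by $\partial_r$ and $\omega''$ is tangent to the level set of $r$. For $\ve_0=0$, the eigenvalues of the curvature operator are $-1$ and $-\lambda^2$ on the first summand. On the second, they are at most $-\lambda\tanh r\tanh\lambda r$ or bounded above by a negative constant. So the curvature form is at most $-c(|\omega'|^2+r^2|\omega''|^2)$. The perturbation of $\g_r$ is $r^2$ times a tensor of $C^2$ norm $O(\ve_0)$, and the second fundamental form of the level sets is $O(r)$. By the Gauss, Codazzi and radial equations, the curvature form changes by $O(\ve_0(|\omega'|+|r||\omega''|)^2)$. Hence it stays nonpositive, and $\cC$ is a core.

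On $\{\rho\leq1\}$ we have $r\Hess r=\frac r2\partial_r\g_r\geq\frac12\lambda^2r^2\g_r$. Along a geodesic this gives $(r^2)''\geq2\dot r^2+\lambda^2r^2(1-\dot r^2)\geq\lambda^2r^2$, and (3) follows from the maximum principle.

The hypersurface $Z=\{r=0,\rho\leq2\}$ is fixed by the isometry $r\mapsto-r$, so it is totally geodesic. It is a piece of the product $\HH^k\times\Sigma$. On a trapped geodesic, $\max(\rho,1)$ is constant. If the geodesic lies in $\{\rho\geq1\}$, then Section \ref{ss-npc} applies. Otherwise it lies in $Z$ by (3), and $s$ is constant. For a geodesic of $Z$, the operator $K$ preserves three parallel subbundles:
\begin{enumerate}[$\circ$]
\item the normal space of $\dot x$ in $T\Sigma$, where it equals $|\dot x|^2$;
\item the line $\R\partial_r$, where it equals $\frac12\partial_r^2\g_r(\dot\gamma,\dot\gamma)=|\dot s|^2+a_\tau(x)|\dot x|^2$;
\item their orthogonal complement, where it lies between $0$ and $|\dot s|^2$.
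\end{enumerate}
This proves (1).

For (2), take times whose distance to both ends of $E$ tends to infinity. In the limit we get a trapped geodesic in $\{\rho\geq1\}$, with $K=\diag(I_{m-1},\lambda^2,0_k)$, and a bounded solution $U\geq0$ defined on $\R$. By comparison $U=\sqrt K$. So $|\tr U-(m-1+\lambda)|\leq\eta$ outside a bounded neighborhood of the ends of $E$.

We turn to (4). By (3) and $|\ddot r|\leq C|r|$, we have $|r|+|\dot r|=O(N^{-10})$ on $[n_1,n_2]$. The Christoffel symbols of $\g$ and of $dr^2+\g_0$ differ by $O(r)$. So $s$ and $x$ have covariant acceleration $O(N^{-10})$ in $\HH^k$ and $\Sigma$. With $v=|\dot s(n_1)|$, we get $|\dot s|=v+O(N^{-9})$ and
$$\ddot\tau=v^2\tau+O(N^{-9}).$$
As $1\leq\tau\leq\cosh1$, this forces $v=O(1/L)$. By the maximum principle, $\tau$ is within $O(N^{-7})$ of the solution of $\ddot\tau=v^2\tau$ with the same boundary values. After rescaling time by $L$, this solution depends smoothly on the three bounded parameters $v^2L^2,\tau(n_1),\tau(n_2)$. Rounding them to multiples of $1/L$ gives (a).

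The distance from $x(t)$ to the affinely parametrized chord with the same endpoints has second derivative at least $-CN^{-10}$, so it is $O(N^{-8})$. As $|\dot x|=1+O(L^{-2})$, the chord has speed $1+O(L^{-2})$, and (b) follows.

Finally, $\partial_r$ and the unit normal to $\dot x$ in $T\Sigma$ have covariant derivative $O(N^{-10})$ along $\gamma$. So they are within $O(N^{-9})$ of parallel orthonormal fields normal to $\dot\gamma$. Since $\dot\gamma$ is within $O(N^{-10})$ of $TZ$, the list above gives (c).
\end{proof}

\subsection{Choice of the normal curvature}\label{ss-choice}

Let $q_0,q_1,D$ be as in the Main Theorem. Take $m=2$, then $\lambda\in(0,1)$ with $q_1(1+\lambda)<1$, and then $k$ with
\begin{equation}\label{eq-k}
q_0k/2\geq8+120/\lambda.
\end{equation}
This fixes $n=k+3$ and $\Sigma$. Let $X$ generate the geodesic flow $\vf_\Sigma$ of $\Sigma$.

For a function $a$ on $\Sigma$ close to $\lambda^2$, let $u_a$ be the positive solution of $Xu+u^2=a$ on $T^1\Sigma$. It is strictly increasing in $a$. The operator $(X+2\lambda)^{-1}w=\int_0^\infty e^{-2\lambda t}w\circ\vf_\Sigma^{-t}dt$ is bounded on the algebra of $\lambda$--H\"older functions, and $w=u_a-\lambda$ solves $w=(X+2\lambda)^{-1}(a-\lambda^2-w^2)$. By the implicit function theorem, $a\mapsto u_a$ is analytic with values in this algebra.

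Fix a smooth $b:\Sigma\to[-1,1]$ with zero mean and nonzero integral along some closed geodesic. For $z=(\alpha,\beta)$ near $0$, let
$$a^z=\lambda^2-\alpha-\beta b,\qquad\cP(z,q)=\text{pressure of }-q(1+u_{a^z})\text{ for }\vf_\Sigma.$$
The function $\cP$ is analytic, and its derivatives are given by the usual formulas \cite{PP}. For $\beta=0$ we have $u_{a^z}=\lambda_\alpha:=\sqrt{\lambda^2-\alpha}$, the equilibrium state is the Liouville measure, and $\cP=1-q(1+\lambda_\alpha)$. Also $(X+2\lambda_\alpha)\partial_\beta u=-b$, so $\partial_\beta u$ is cohomologous to $-b/2\lambda_\alpha$. It has zero mean and positive asymptotic variance $V_\alpha$. Therefore, at $\beta=0$,
$$\partial_\alpha\cP=\frac q{2\lambda_\alpha},\qquad\partial_\beta\cP=0,\qquad\partial_\beta^2\cP=-q\int\partial_\beta^2u+q^2V_\alpha.$$
The ratio $\varrho=\partial_\beta\cP/\partial_\alpha\cP$ thus satisfies $\partial_q\varrho=2\lambda_\alpha V_\alpha\beta+O(\beta^2)$. Choose $z_0=(\alpha_0,\beta_0)$ with $0<\beta_0\ll\alpha_0\ll1$. On a neighborhood of $\{z_0\}\times[q_0,q_1]$ we have
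\begin{equation}\label{eq-twist}
\partial_\alpha\cP>0\quad\text{and}\quad\partial_q\varrho>0.
\end{equation}

Write $D=\{d_1,d_2,\ldots\}$. The open intervals $I_j=\big(\sum_{d_i<d_j}2^{-i},\sum_{d_i\leq d_j}2^{-i}\big)\subset(0,1)$ are disjoint and ordered like the $d_j$. Take smooth functions $\theta_j\geq0$, positive exactly on $I_j$, with $\sum_j\|\theta_j\|_{C^j}$ very small. Define a smooth path $z:\R\to\R^2$ as follows. It equals $0$ for $t\leq-1$, moves monotonically along the segment $[0,z_0]$ for $-1\leq t\leq-\frac12$, and for $t\geq-\frac12$ solves
$$\dot z=\sum_j\theta_j(t)\big(-\varrho(z,d_j),1\big).$$
The path is $C^2$ small, it is constant for $t\geq1$, and \eqref{eq-twist} holds along it for $t\geq-\frac12$. We use the core \eqref{eq-metric} with
$$a_\tau=a^{z(19-16\tau)},$$
and write $u_\tau=u_{a_\tau}$. By Lemma \ref{lem-core}(1), $p(q)=\max_t\cP(z(t),q)$. The function $a^z$ is strictly decreasing along $[0,z_0]$, so $\cP$ is strictly increasing there. Hence there is $\eta\in(0,1)$ such that
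\begin{equation}\label{eq-eta}
p(q)\geq1-q(1+\lambda)+2\eta>0\quad\text{for all }q\in[q_0,q_1].
\end{equation}

\medskip
\noindent
{\sc Claim:} $p$ is differentiable at $q\in(q_0,q_1)$ if and only if $q\notin D$.

\begin{proof}[Proof of the claim]
The maximum of a compact family of smooth functions is differentiable at $q$ if and only if all maximizers have the same derivative at $q$. It is enough to consider $t\in[0,1]$. Off the intervals $I_j$ we have $\dot z=0$, and on $I_j$
$$\tfrac d{dt}\cP(z(t),q)=\theta_j\,\partial_\alpha\cP\cdot[\varrho(z,q)-\varrho(z,d_j)].$$
By \eqref{eq-twist}, this has the sign of $q-d_j$. So the maximizing $t$ form an interval which meets no $I_j$ with $d_j\neq q$. If $q\notin D$, then $z$ is constant on this interval and $p$ is differentiable at $q$. If $q=d_j$, the interval contains $I_j$, where $\frac d{dt}\partial_q\cP(z(t),q)=\theta_j\,\partial_\alpha\cP\,\partial_q\varrho>0$. So $p$ is not differentiable at $d_j$.
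\end{proof}

\subsection{The sum over passages}

We check the hypothesis of Proposition \ref{prop-insert} for $\mathcal I=[q_0,q_1]$. All constants are uniform in $q\in\mathcal I$. Passages of bounded length have finitely many addresses, and each address contributes at most $1$. So let $\gamma$ be a passage of length $T\in(N-1,N]$, with $N$ a large integer. If its inner interval has length at least $3\ell$, let $n_1,n_2,L,\bar\tau,\bar x$ be given by Lemma \ref{lem-core}(4). Otherwise put $n_1=n_2=L=0$.

Outside $[n_1,n_2]$, the passage spends time at most $3\ell$ in $\{\rho\leq1\}$. By Lemma \ref{lem-core}(2),
\begin{equation}\label{eq-outer}
\int_{[0,T]\setminus[n_1,n_2]}\tr U\,dt\geq(1+\lambda-\eta)(N-L)-6\ell-C.
\end{equation}

On $[n_1,n_2]$, put $\bar a(t)=a_{\bar\tau(t)}(\bar x(t))$ and $\bar u(t)=u_{\bar\tau(t)}(\dot{\bar x}(t))$. Then $\bar u'+\bar u^2=\bar a+O(1/L)$, and Lemma \ref{lem-core}(4) gives
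$$K\geq\diag(1-C/L,\ \bar a-C/L,\ -CN^{-9}I_k).$$
Let $v_1,v_2\geq0$ vanish at $n_1$ and solve $v_1'+v_1^2=1-C/L$ and $v_2'+v_2^2=\bar a-C/L$. Let $v_3=\frac1{2(1+t)}$, so that $v_3'+v_3^2=-\frac1{4(1+t)^2}\leq-CN^{-9}$. Since $U(n_1)\geq(1+n_1)^{-1}I$, comparison gives $U\geq\diag(v_1,v_2,v_3I_k)$. By \eqref{eq-stab},
\begin{equation}\label{eq-middle}
\int_{n_1}^{n_2}\tr U\,dt\geq\int_{n_1}^{n_2}(1+\bar u)\,dt+\frac k2\log\frac{1+n_2}{1+n_1}-C.
\end{equation}

Let $\phi_{q,\tau}$ be $-q(1+u_\tau)$ minus its pressure. This pressure is at most $p(q)$. Combining \eqref{eq-eta}, \eqref{eq-outer} and \eqref{eq-middle}, we obtain
$$J(\gamma)^{-q}e^{-p(q)T}\leq Ce^{6\ell}e^{-(1+\eta)(N-L)}\Big(\frac{1+n_1}{1+n_2}\Big)^{qk/2}\exp\int_{n_1}^{n_2}\phi_{q,\bar\tau(t)}(\dot{\bar x}(t))\,dt.$$
As $n_1\leq N-L$ and $n_2\geq L$, considering the cases $L\geq N/2$ and $L<N/2$ shows that
$$e^{-\eta(N-L)}\Big(\frac{1+n_1}{1+n_2}\Big)^{qk/2}\leq CN^{-q_0k/2}.$$

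The address of $\gamma$ is a product $g_1g_2g_3$, corresponding to the cuts at $n_1$ and $n_2$. Fix $n_1,n_2,\bar\tau$. There are $O(e^{N-L})$ possible pairs $(g_1,g_3)$. The address of $\bar x$ determines $g_2$ up to $O(1)$ choices. So by Lemma \ref{lem-slow}, the supremum of the last exponential factor, summed over $g_2$, is $O(N)$. There are $O(N^2)$ pairs $(n_1,n_2)$ and $O(N^3)$ functions $\bar\tau$, and $e^{6\ell}=N^{120/\lambda}$. By \eqref{eq-k},
$$\sum_gW_q(g)\leq C+C\sum_NN^{6+120/\lambda-q_0k/2}<\infty.$$

Proposition \ref{prop-insert} now gives a manifold $M_\delta$ with $P(q\psi^u)=p(q)/\delta$ on $[q_0,q_1]$. Part (1) follows from the claim, and part (2) holds because $\Lambda=\Sing$. Every point of the path $z$ is attained for some $\tau\in[\frac98,\frac54]$, hence on a $(k-1)$--sphere of points $y$. If the point is a maximizer for $q$, each of the corresponding sets $T^1(\{y\}\times\Sigma)$ carries an ergodic equilibrium state. This gives part (3), and the Main Theorem is proved. \qed

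\section{Applications to low dimensions and negative parameters}

We now apply the construction of Section \ref{ss-insert} to other cores.

\begin{proof}[Proof of Theorems \ref{thm-low} and \ref{thm-quartic}]
Take the warped product with $B=\HH^{n-m}$, $R=2$ and $f=F(\rho)$. For Theorem \ref{thm-low}, let $F=1$ on $[0,1]$ and $F''>0$ on $(1,2]$. Take $m=n-1$ if $q_0>\frac13$, and $m=2$ otherwise. For Theorem \ref{thm-quartic}, let $F=1+\rho^4$ and $m=n-1$.

In all cases $\Lambda$ is the union of the sets $T^1(\{y\}\times\Sigma)$ with $f(y)=1$, and $K=\diag(I_{m-1},0)$ on $\Lambda$. So $p(q)=(1-q)(m-1)$, and the ergodic equilibrium states on $\Lambda$ are the Liouville measures of these copies of $\Sigma$. It is enough to show that $\sum_gW_{q_0}(g)<\infty$. Indeed, a convex combination of \eqref{eq-main} at $q_0$ with the Ruelle inequality $h(\mu)-\chi(\mu)\leq0$ then gives $h(\mu)-q\chi(\mu)<p(q)/\delta$ whenever $q\in[q_0,1)$ and $\mu(\cO)>0$.

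Let $\gamma=(y,x)$ be a passage of large length $T$, lifted to the universal cover. Let $\sigma(t)\leq t$ be the arc length of $x$. The product $Y$ of $B$ with the line containing $x$ is totally geodesic, so the Jacobi equation splits into a part normal to $Y$ and a part tangent to $Y$. The normal part is scalar, of rank $m-1$. Killing fields of $\HH^m$ provide the solution $f(y(t))e^{\sigma(t)}$, whose initial data are bounded. Hence
$$J(\gamma)\geq c\,e^{(m-1)\sigma(T)}J_Y,$$
where $J_Y$ is the Jacobian of $\gamma$ in $Y$. Suppose that $J_Y\geq cT^\nu$. Let $|g|$ be the displacement of a base point of $\HH^m$ by the address $g$, so that $T\geq\sigma(T)\geq|g|-C$. Then
$$W_{q_0}(g)\leq Ce^{-(m-1)|g|}(1+|g|)^{-q_0\nu},$$
which is summable if $q_0\nu>1$. Since $U\geq(1+t)^{-1}I$, we can always take $\nu=n-m$. This settles the case $q_0\leq\frac13$.

It remains to prove, for $m=n-1$, that we can take $\nu=3$ for both functions $F$, and $\nu=5$ for the quartic one. Now $Y$ is the surface $dr^2+F(r)^2d\sigma^2$, with $F$ even, and $J_Y\geq\mathsf S(T)$. The Killing field $\partial_\sigma$ gives the Jacobi field $j=F\dot r$. It satisfies $j^2=F^2-\kappa^2$ and $j'=F'(r)$. A geodesic that enters with $\kappa=1$ never leaves, so there are two cases.

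If $\kappa<1$, then $\gamma$ crosses the core, $|j(0)|=|j(T)|\geq c$ and $\int|j|\,dt=\int F\,dr\leq C$. By Jensen's inequality,
$$\mathsf S(T)=j(0)j(T)\int_0^Tj^{-2}dt\geq cT^3.$$
In the quartic case $j^2$ is comparable to $E+r^4$, where $E=1-\kappa^2$. Using $dt=F\,dr/|j|$ we get $T\leq CE^{-1/4}$ and $\int j^{-2}dt\geq cE^{-5/4}\geq cT^5$.

If $\kappa>1$, then $\gamma$ turns at time $T/2$, at a point $r_*$ that we may assume positive. By \eqref{eq-warp}, $\ddot r\geq cF'(r_*)$. So $F'(r_*)\leq CT^{-2}$, and consequently $j(T)\geq c$. Let $\mathsf C_*$ and $\mathsf S_*=j/F'(r_*)$ be the solutions with data $(1,0)$ and $(0,1)$ at time $T/2$. We have $\mathsf S_*(T)/\mathsf C_*(T)=\int_{T/2}^T\mathsf C_*^{-2}dt\leq T/2$. By the symmetry about $T/2$,
$$\mathsf S(T)=2\mathsf C_*(T)\mathsf S_*(T)\geq\frac{4j(T)^2}{TF'(r_*)^2}\geq cT^3.$$
In the quartic case $j^2\geq r^4-r_*^4$, so $T\leq C/r_*$. Then $F'(r_*)\leq CT^{-3}$ and $\mathsf S(T)\geq cT^5$.
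\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-negative}]
Use the core \eqref{eq-metric} with $m=1$, $k=n-2\geq3$ and $\lambda=\frac12$. Take $a_\tau$ independent of $x$ and nonincreasing in $\tau$, with negative derivative at $\tau=1$. The core is then a warped product, and we denote its warping function again by $f$. It is invariant under the group $O(k)$ of isometries of $B$ that fix the {\em axis} $\{s=o\}$ pointwise. Let $\xi\in\R^k$ be the coordinates orthogonal to the axis in the hyperboloid model. The surface $\Pi=\{\xi=0\}\subset\cC$ is totally geodesic.

Put $\lambda_*=\sqrt{a_1}>\lambda$. Since $|\xi|^2=(\tau^2-1)\cosh^2r$, we have $\sqrt{a_\tau}\leq\lambda_*-c|\xi|^2$ on $\{\rho\leq1\}$. The trapped set consists of closed orbits. For $q<0$ we have $p(q)=|q|\lambda_*$, attained only by the two orientations of $\{o\}\times\Sigma$.

It is enough to prove \eqref{eq-main} for one $q\in[q_0,0)$. Indeed, it then gives $\chi(\mu)<\lambda_*/\delta$ whenever $\mu(\cO)>0$, so these measures are not equilibrium states for any smaller $q$ either. We will obtain \eqref{eq-main} after rotating the core.

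For a passage, let $T'=T_2-T_1$ be the length of the inner interval, and let $\Xi=\int_{T_1}^{T_2}|\xi|^2dt$. Both are zero if the interval is empty. Call the passage {\em $\ve$--axial} if $T'\geq1/\ve$ and $\Xi\leq\ve^2T'$.

\medskip
\noindent
{\sc Claim 1:} If $0<\ve\leq1$ and the passage $\gamma$ is not $\ve$--axial, then
$$\log J(\gamma)\leq\lambda_*T-c\ve^2T+C\log(2+T).$$

\begin{proof}[Proof of Claim 1]
We may assume $T$ large. Apply Lemma \ref{lem-core} with $N=\lceil T\rceil$ and $\eta=\frac12(\lambda_*-\lambda)$. Outside the inner interval, $\int\tr U\leq(\lambda_*-\eta)(T-T')+C$. The inner interval minus $[n_1,n_2]$, or all of it if $T'<3\ell$, has length $O(\log N)$.

On $[n_1,n_2]$, the diagonal entries satisfy $U_{ii}'+U_{ii}^2\leq K_{ii}$. For the last $k$ of them $K_{ii}=O(L^{-2})$, so $U_{ii}\leq C/(1+t-n_1)$ by scalar comparison. For the first one, comparison and \eqref{eq-stab} with $\bar v=\sqrt{a_{\tau(t)}}$ give $\int U_{11}\leq\int\sqrt{a_{\tau(t)}}+C$. Altogether,
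$$\log J(\gamma)\leq\lambda_*T-c(T-T'+\Xi)+C\log N.$$
If $\gamma$ is not $\ve$--axial, then $T-T'+\Xi\geq\ve^2T-1$.
\end{proof}

For $e\in S^k$, let $\g_e$ be the metric on $M_\delta$ obtained by rotating the core so that its axis points in the directions $\pm e$. These metrics agree outside the core. We choose $M_0$ so that the tube coordinates of $M_\delta$ extend to $\rho\leq R_1+2$, where $R_1\geq10$ is fixed in Claim 3. The {\em direction} of a point of the tube outside the core is its coordinate in $S^k$.

\medskip
\noindent
{\sc Claim 2:} Let $\ve$ be small. When an $\ve$--axial passage of $\g_e$ is extended forward or backward, its direction stays within $C\ve$ of $e$ or $-e$ until it leaves the tube. The constant is independent of $\delta$ and $R_1$.

\begin{proof}[Proof of Claim 2]
We work in the units of $\cC$. Let $t_m$ be the midpoint of the inner interval. On this interval, \eqref{eq-warp} gives $\ddot\xi=\Theta\xi$, where
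$$\Theta=|\dot y|^2+\kappa^2f^{-3}\Big(\tanh r\,\partial_rf+\frac{\tau\,\partial_\tau f}{\cosh^2r}\Big)=|\dot y|^2+O(r^2).$$
We have $|\dot y|^2=1-\kappa^2f^{-2}$ and $f=1+O(r^2)$. Also $|\dot y(t_m)|=O(1/T')$, by Lemma \ref{lem-core}(4) with $N=T'$. By Lemma \ref{lem-core}(3),
$$|\Theta|\leq C\big(T'^{-2}+e^{-\lambda(t-T_1)}+e^{-\lambda(T_2-t)}\big).$$
On the middle third, $\Theta=O(T'^{-2})$ and the mean of $|\xi|^2$ is at most $3\ve^2$. Rescaling time by $T'$, we get $|\xi(t_m)|+T'|\dot\xi(t_m)|\leq C\ve$. Since $\int_{t_m}^{T_2}(1+T_2-t)|\Theta|\,dt\leq C$, Gronwall's inequality gives $|\xi|+|\dot\xi|\leq C\ve$ on $[t_m,T_2]$.

At time $T_2$ we have $\rho=1$ and $\dot\rho\geq0$, and the velocity is within $C\ve$ of $T\Pi$. As $\rho$ has uniformly convex level curves on $\Pi\cap\{\rho\geq\frac12\}$, the geodesic leaves $\cC$ in bounded time, still within $C\ve$ of $T\Pi$. At that moment its direction is within $C\ve$ of $\pm e$. From then on its angular speed is $O(\ve)/G^2$, by conservation of angular momentum. We have $G\geq\rho$, and $\rho$ grows at least linearly by \eqref{eq-cone} and convexity. So the direction changes by $O(\ve)$ in total. The backward extension is symmetric.
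\end{proof}

The {\em sign} of a passage is the direction in which it winds around the circle $\Sigma$, taken positive if $\kappa=0$. A {\em chain} is a geodesic segment that starts with a passage and ends with a different one. Its {\em interior} is the part between these two. The next claim says that the combinatorics of a chain with axial ends almost determine the rotation.

\medskip
\noindent
{\sc Claim 3:} There are $R_1,C_2$ and a closed ball $A_{-1}\subset S^k$, independent of $\delta$, such that the following holds for small $\ve$. Let $e,e'\in A_{-1}$, and let $\gamma,\gamma'$ be chains for $\g_e,\g_{e'}$ whose end passages are $\ve$--axial. If corresponding end passages have the same sign and the interiors have the same address, then $d(e,e')\leq C_2\ve$.

\begin{proof}[Proof of Claim 3]
We work in the units of $M_\delta$, with constants independent of $\delta$ and $R_1$. Put $\Delta=d(e,e')+\ve$, which is small if $A_{-1}$ and $\ve$ are. Let $\Phi$ be a diffeomorphism that rotates each sphere of the tube, takes $e'$ to $e$ by a fixed rotation on $\{\rho\leq5\}$, and is the identity outside $\{\rho\leq6\}$. It is an isometry from $\g_{e'}$ to $\g_e$ off the shell $\{5\leq\rho\leq6\}$, and we can take it $O(\Delta)$--close to the identity in $C^2$ on the shell. For $\g_e$, the curve $\gamma''=\Phi\circ\gamma'$ is a geodesic off the shell. On the shell it has speed $1+O(\Delta)$ and acceleration $O(\Delta)$.

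Lift $\gamma,\gamma''$ so that their interiors start in $\cF$. Let $u(t)$ be the distance from $\gamma''(t)$ to the segment $\gamma$, which is a convex set. The function $u$ is convex while $\gamma''$ is in $\{\rho\leq5\}$. Unit balls centered outside $\{\rho<4\}$ have curvature $-1$. At such points, Hessian comparison gives, in the sense of distributions,
\begin{equation}\label{eq-u}
u''\geq\tanh(\min\{u,1\})\,(\tfrac12-u'^2)-C\Delta\quad\text{and}\quad u''\geq-C\Delta.
\end{equation}

Let $t_a$ be the first time $\gamma''$ leaves $\{\rho<4\}$, and $t_b$ the last time it enters. Both initial passages end in $\cF$, after moving a distance at least $c\delta/\ve$ in the same direction along a lifted core of width $O(\delta)$. So $u\leq C\delta$ at some time at least $c\delta/\ve$ before $t_a$. By convexity, $u'(t_a)\geq-C\ve$. Similarly, $u'(t_b)\leq C\ve$.

The maximum of $u$ on $[t_a,t_b]$ is attained at a time $t_*$ when $\gamma''$ is outside $\{\rho<4\}$. Each excursion outside this set lasts at least $2$. Reversing time if necessary, we may assume that \eqref{eq-u} holds on $[t_*,t_*+1]\subset[t_a,t_b]$ and that the right derivative of $u$ at $t_*$ is at least $-C\ve$. As $u\leq u(t_*)$, the second inequality of \eqref{eq-u} gives $|u'|\leq C\Delta$ on $[t_*,t_*+\frac12]$. Integrating the first one over this interval, we get $u(t_*)\leq C\Delta$.

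Consider the first point of $\gamma''$ with $\rho=R_1$. There $\gamma''=\gamma'$, so its direction is within $C\ve$ of $\pm e'$ by Claim 2. It is within $C\Delta\leq1$ of a point of $\gamma$. Since the lifted tube is convex, the latter point lies on the forward extension of the first passage of $\gamma$, so its direction is within $C\ve$ of $\pm e$. The two directions differ by at most $Ce^{-R_1}\Delta$. Hence $\Delta\leq C\ve+Ce^{-R_1}\Delta$, and we fix $R_1$ with $Ce^{-R_1}\leq\frac12$.
\end{proof}

We now select the rotation. Fix $q\in[q_0,0)$ with $|q|\leq1$ and $C|q|\leq\frac14$, where $C$ is the constant of Claim 1. Let $Q$ be a large number. The {\em level} of a passage is the largest $j\geq1$ for which it is $Q^{-j}$--axial, and $0$ if there is none. Define $W(g,j)$ like $W_q(g)$, using only passages of level $j$. Here $g\in H=\Z$, and $|g|\leq C(1+T)$. By Claim 1 with $\ve=Q^{-j-1}$,
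$$W(g,j)\leq C\sup_{1+T\geq c|g|}(2+T)^{1/4}e^{-c\ve^2T}\leq C\ve^{-1/2}e^{-c\ve^2|g|}.$$
Therefore, with $C_3\geq1$ independent of $Q$ and $\delta$,
\begin{equation}\label{eq-Wj}
W_j:=\sum_gW(g,j)\leq C_3Q^{5(j+1)/2}.
\end{equation}
Let $w(g)$ be the supremum of $w_q(g)$ over all $e$. The proof of Lemma \ref{lem-link} does not depend on $e$, so $\sum_gw(g)\to0$ as $\delta\to0$.

The {\em word} of a chain records the signs of its end passages and, in order, the address of each link and the address and level of each interior passage. The {\em mass} of a word is the product of the corresponding numbers $w(g)$ and $W(g,j)$. For $j\geq-1$, a {\em $j$--chain} is a chain whose end passages have level $>j$ and whose interior passages have level $\leq j$. For $A\subset S^k$, let $Z_j(A)$ be the total mass of the words that occur as words of $j$--chains for some $e\in A$.

We have $Z_{-1}(A_{-1})\leq4\sum_gw(g)$. For $j\geq0$, the interior passages of level $j$ split a $j$--chain into $(j-1)$--chains. Hence
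\begin{equation}\label{eq-rec}
Z_j(A)\leq Z_{j-1}(A)\sum_{l\geq0}\big(W_jZ_{j-1}(A)\big)^l.
\end{equation}

Let $r_0$ be the radius of $A_{-1}$. A ball of radius $r_0Q^{-j}$ contains at least $cQ^k$ closed balls of radius $r_0Q^{-j-1}$ at mutual distances larger than $C_2Q^{-j-1}$. Since $k\geq3$, we can fix $Q$ such that $cQ^k\geq2Q^{5/2}$ and Claim 3 applies for $\ve\leq1/Q$. Then fix $\delta$ such that $Z_{-1}(A_{-1})\leq(2C_3)^{-1}Q^{-5/2}$. We construct nested closed balls $A_j$ of radius $r_0Q^{-j-1}$ with
\begin{equation}\label{eq-Z}
Z_j(A_j)\leq(2C_3)^{-1}Q^{-5(j+2)/2}.
\end{equation}
Given $A_{j-1}$, the inequalities \eqref{eq-Wj} and \eqref{eq-rec} yield $Z_j(A_{j-1})\leq2Z_{j-1}(A_{j-1})$. By Claim 3, no word of a $j$--chain occurs for two of the separated smaller balls. So one of them carries at most a fraction $(2Q^{5/2})^{-1}$ of the mass, and we take it as $A_j$. Let $e$ be the common point of the $A_j$, and write $Z_j=Z_j(\{e\})$. By \eqref{eq-Wj} and \eqref{eq-Z},
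$$Z_j\leq\tfrac12\quad\text{and}\quad Z_jW_{j+1}\leq\tfrac12\quad\text{for all }j\geq-1.$$

Finally, we prove \eqref{eq-main} for $\g_e$. Let $\mu$ be ergodic with $\mu(\cO)>0$. If typical geodesics miss the core, apply Lemma \ref{lem-entropy} with $\Omega=w$. Otherwise, let $j\geq-1$ be such that typical geodesics make passages of level $>j$. After the first of these, the geodesic is an infinite concatenation of blocks. Each block is the interior of a $j$--chain followed by a passage of level $>j$. Let $\Omega_j(g)$ be the total mass of the words of $j$--chains whose interior has address $g$, so that $\sum_g\Omega_j(g)=Z_j$.

If the levels of typical passages are bounded, take $j+1$ to be the largest one. Then $\Omega=\sum_{l\geq1}(\Omega_j*W(\cdot,j+1))^{*l}$ is summable, and its value at the address of a concatenation of blocks is at least the weight of the concatenation. As in Proposition \ref{prop-insert}, Lemma \ref{lem-entropy} gives \eqref{eq-main}.

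If the levels are unbounded, take any $j\geq0$ and replace $W(g,j+1)$ by $4^{-|g|-1}$. The function $\Omega$ is still summable. A passage of level $>j$ has $T\geq1$, so $J(\gamma)^{-q}e^{-p(q)T}\leq e^{CT}4^{-|g|-1}$ with $C$ independent of $j$. We thus get \eqref{eq-main} up to an error $C\mu(E_j)/\delta$, where $E_j$ is the set of vectors tangent to passages of level $>j$. Every passage has finite level, so $\mu(E_j)\to0$ as $j\to\infty$. This proves \eqref{eq-main}, and with it the theorem.
\end{proof}

\end{document}
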